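\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\boldsymbol{E}}
\newcommand{\F}{\boldsymbol{F}}
\newcommand{\G}{\boldsymbol{G}}
\newcommand{\va}{\boldsymbol{a}}
\newcommand{\vb}{\boldsymbol{b}}
\newcommand{\vm}{\boldsymbol{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sca}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Minimal clusters in space with non-spherical faces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

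\begin{abstract}
We prove that area-minimizing soap bubble clusters in $\RR^3$ are not always made of pieces of spheres and planes. For every sufficiently large $N$ there is a nonempty open set of $N$-tuples of volumes for which every minimizer has a non-spherical face.
\end{abstract}

\section{Introduction}

A minimal cluster is a family of $N$ regions of $\RR^3$ with assigned volumes whose interfaces have the least total area. We study whether these interfaces must be pieces of spheres or planes. When they are, we call the cluster \emph{spherical}.

Minimal clusters exist for all volumes, by Almgren~\cite{Alm}. Taylor~\cite{Tay} proved that they consist of surfaces of constant mean curvature which meet according to Plateau's laws. In the plane a curve of constant curvature is a circular arc or a segment, so the corresponding question has a positive answer for every $N$ (Morgan~\cite{Mor}).

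In space the minimizer for $N=1$ is a ball. For $N=2$ it is the standard double bubble, by Hutchings, Morgan, Ritor\'e and Ros~\cite{HMRR}. Milman and Neeman~\cite{MN} settled $N=3$, and showed that minimal clusters of $N\le n$ regions in $\RR^n$ are spherical. The recent preprints \cite{Wang,LWXZ,Crit} prove Sullivan's multi-bubble conjecture for all $N\le n+1$, which includes $N=4$ in $\RR^3$. All these minimizers are spherical.

This pattern has long been expected to stop. Sullivan's computer picture of a cluster of six bubbles with a saddle-shaped central film dates from 1990~\cite{Sul}. However, that cluster has not been proved to be minimal. As far as we know, the evidence for a non-spherical minimizer, with any number of regions, has remained numerical (see Milman~\cite[Sections 3 and 9]{Mil}).

In Theorem~\ref{thm:main} we prove that there is $N_0$ such that, \emph{for every $N\ge N_0$ and all volumes in a nonempty open subset of $\RR^N_+$, no minimal cluster is spherical}. For infinitely many $N$ the examples have connected regions with volumes between two absolute constants. We do not compute $N_0$, and we do not decide whether Sullivan's cluster is minimal.

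The proof identifies no minimizer. It starts from an idea of Paolini and Tamagnini~\cite[Section 3]{PT}. They give a component of a region to a neighbour and then dilate the whole cluster, which is admissible once the volume constraints are relaxed to inequalities. This bounds the size of the components from below, and hence bounds their number. We apply this variation to a problem in which the number of regions is free and only a concave function of the volumes is constrained. The bounds then become independent of $N$, and we obtain minimal clusters whose regions have bounded diameter and fill an arbitrarily large ball. On the other hand we show, by an argument from the theory of flexible polyhedra \cite{CSW,GGLS}, that a spherical cluster with generic volumes cannot have this shape.

Section~\ref{sec:notation} fixes the notation and states the known results we use. Section~\ref{sec:general} gives a density estimate which does not depend on $N$. In Section~\ref{sec:free} we construct the minimal clusters just described (Proposition~\ref{prop:nearby}). In Section~\ref{sec:spherical} we prove that deformations of a generic spherical cluster which preserve the curvatures also preserve the volumes (Proposition~\ref{prop:bellows}). In Section~\ref{sec:generic} we deduce that spherical clusters with generic volumes are thin (Theorem~\ref{thm:thin}). Section~\ref{sec:main} combines the two results.

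\section{Notation and preliminary results}\label{sec:notation}

An \emph{$N$-cluster} $\E=(E_1,\dots,E_N)$ is a family of disjoint subsets of $\RR^3$ of finite volume and perimeter, some of which may be empty. We set $\Omega(\E)=E_1\cup\dots\cup E_N$ and call its complement $E_0$ the \emph{external region}. We write
\[
\vm(\E)=(|E_1|,\dots,|E_N|),\qquad P(\E)=\frac12\sum_{i=0}^N P(E_i).
\]
The isoperimetric inequality, in the form $P(A)\ge4|A|^{2/3}$, gives
\begin{equation}\label{eq:isop}
|\Omega(\E)|^{2/3}\le\sum_{i=1}^N|E_i|^{2/3}\le P(\E).
\end{equation}
For $\va\in[0,\infty)^N$ let $I(\va)$ be the infimum of $P(\E)$ subject to $\vm(\E)=\va$, and let $\M(\va)$ be the set of minimizers. These are the \emph{minimal} clusters. As in \cite{Wic,PT}, $\M^*(\va)$ is the set of \emph{weak minimizers}, for which the constraint is $\vm(\E)\ge\va$ componentwise. The letters $c,C$ denote positive absolute constants which may change from line to line.

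\begin{definition}[regular cluster]
A cluster is \emph{regular} if, after a change on null sets, $E_0,\dots,E_N$ are open, $E_1,\dots,E_N$ are bounded, and the \emph{film} $K=\RR^3\setminus\bigcup_{i=0}^NE_i$ has the following form. Near each of its points, $K$ is the image of a plane, of three half-planes meeting at $120$ degrees, or of the cone over the edges of a regular tetrahedron, under a $C^1$ diffeomorphism whose differential at that point is an isometry. The two, three or four local sectors belong to different regions.

Thus $K$ consists of \emph{faces}, \emph{edges} and \emph{vertices}. The components of $\RR^3\setminus K$ are the \emph{chambers}. Two regions are \emph{adjacent} if they share a face. The cluster is \emph{connected} if each of $E_0,\dots,E_N$ is a single chamber. It is \emph{spherical} if each face lies in a sphere or a plane.
\end{definition}

\begin{theorem}[existence and regularity]\label{thm:reg}\cite{Alm,Tay,Mag}
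The set $\M(\va)$ is not empty, and each of its elements is regular. Each has \emph{pressures} $p_0=0,p_1,\dots,p_N$ such that, for all smooth vector fields $Y$,
\begin{equation}\label{eq:first}
\int_K\operatorname{div}_KY\,d\HH^2=\sum_{i=1}^Np_i\int_{E_i}\operatorname{div}Y .
\end{equation}
\end{theorem}

In particular the principal curvatures of a face between $E_i$ and $E_j$ have sum $p_i-p_j$, and $2P(\E)=3\sum p_i|E_i|$. The functionals $Y\mapsto\int_{E_i}\operatorname{div}Y$ of the nonempty regions are linearly independent.

We record three standard consequences. First, $I$ is subadditive, and it is continuous on $[0,\infty)^N$: to pass to nearby volumes, shrink the cluster slightly, delete very small regions and add small balls. Second, by continuity and \eqref{eq:isop}, weak minimizers exist. They are minimal, and $p_i=0$ whenever $|E_i|>a_i$. Third, the closure of $\Omega(\E)$ is connected if $\E$ is minimal. Otherwise we could translate one part until it touches the rest. The result would be a minimal cluster whose film has density at least $2$ at some point, which Theorem~\ref{thm:reg} excludes.

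\begin{theorem}[compactness]\label{thm:comp}\cite{NPST,Mag}
Let $\E^k$ be $N$-clusters with bounded perimeters and $\vm(\E^k)\to\va$.
\begin{enumerate}
\item Along a subsequence there are at most countably many clusters $\F^j$, each an $L^1_{\rm loc}$ limit of translates of $\E^k$, with $\sum_j\vm(\F^j)=\va$ and $\sum_jP(\F^j)\le\liminf P(\E^k)$.
\item If $\E^k\to\E$ in $L^1$ and $P(\E^k)\to P(\E)$, then the measures $\nu\otimes\nu\,d\HH^2$ on the interfaces converge weakly, where $\nu$ is the unit normal.
\end{enumerate}
\end{theorem}

The second statement is Reshetnyak's continuity theorem, applied to each region.

\begin{theorem}[varifolds]\label{thm:var}\cite{All,AA}
A sequence of integral $2$-varifolds in $\RR^3$ with uniformly bounded mean curvature and locally bounded mass has a subsequence converging to a varifold of the same kind. The supports converge locally in the Hausdorff sense. At each point of its support the limit has a tangent cone, whose support is the cone over a finite union of geodesic arcs of the unit sphere.
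\end{theorem}

\section{Estimates on general clusters}\label{sec:general}

Let $d(\E,\E')$ be the volume of the set of points whose labels in $\E$ and $\E'$ differ. Given $\Lambda\ge1$, we call a minimal $N$-cluster $\E$ \emph{$\Lambda$-minimal} if
\[
P(\E)\le P(\E')+\Lambda\,d(\E,\E')
\]
for all $N$-clusters $\E'$ with $d(\E,\E')\le1/\Lambda$. The results of this section are of a well-known type (see \cite{TC} and \cite[Chapter 30]{Mag}). We prove them because we need constants independent of $N$.

\begin{lemma}[elimination]\label{lem:elim}
Let $\E$ be $\Lambda$-minimal, let $B_r$ be a ball of radius $r\le1/\Lambda$, and let $A$ be a union of chambers. Suppose that the other chambers meeting $B_r$ belong to at most $m$ regions. If $|A\cap B_r|\le(r/(2m+2))^3$, then $A$ does not meet the concentric ball $B_{r/2}$.
\end{lemma}

\begin{proof}
Let $v(s)=|A\cap B_s|$. One of the $m$ regions lies across at least the fraction $1/m$ of the boundary of $A$ in $B_s$. Giving $A\cap B_s$ to that region shows that $P(A;B_s)\le m(v'+\Lambda v)$ for almost all $s<r$. Since $m\Lambda v^{1/3}\le1$,
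\[
4v^{2/3}\le P(A;B_s)+v'\le(m+1)v'+v^{2/3}.
\]
So $(v^{1/3})'\ge1/(m+1)$ where $v>0$. If $v(r/2)>0$ we get $v(r)^{1/3}>r/(2m+2)$, a contradiction.
\end{proof}

\begin{proposition}[density]\label{prop:density}
For every $\Lambda$ there is $v_\Lambda>0$ with the following property. If $A$ is a chamber of a $\Lambda$-minimal cluster, with any number of regions, then
\[
|A\cap B(x,1)|\ge v_\Lambda\qquad\text{for all }x\in\overline A.
\]
In particular a bounded chamber has diameter at most $2|A|/v_\Lambda$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:elim} it is enough to find $m=m(\Lambda)$ such that every ball of radius $1/m$ meets at most $m$ regions. Suppose instead that $B(0,1/k)$ meets more than $k$ regions of a $\Lambda$-minimal cluster $\E^k$, for every $k$.

The films $K^k$ have mean curvature at most $\Lambda$. Their areas are locally uniformly bounded, as we see by giving a small ball to the external region. By Theorem~\ref{thm:var} a subsequence converges to a varifold whose support contains $0$. Let $Z$ be the support of a tangent cone at $0$. Along a further subsequence we can choose $r_k\to0$ so slowly that $kr_k\to\infty$ and $K^k/r_k\to Z$ locally in the Hausdorff sense.

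The set $Z$ is null, and $B(0,1)\setminus Z$ has a finite number $m$ of components. Choose a compact connected subset of each, so that together they cover $B(0,1)$ up to volume $(2m+2)^{-3}$. For large $k$ each of these sets, scaled by $r_k$, lies in a single region of $\E^k$. By Lemma~\ref{lem:elim} no other region meets $B(0,r_k/2)$. This ball contains $B(0,1/k)$, a contradiction.

For the last statement, a chamber of diameter larger than $2j$ contains $j+1$ points at mutual distance at least $2$.
\end{proof}

\section{Clusters with a free number of regions}\label{sec:free}

Let $h(t)=t/(1+t)$. This function is increasing, strictly concave and $1$-Lipschitz, and $h(t)\le\min\{1,t\}\le t^{2/3}$. Define
\[
H(\E)=\sum_{i\ge1}h(|E_i|),\qquad
\gamma=\inf\frac{P(\E)}{H(\E)},\qquad
e(\E)=P(\E)-\gamma H(\E)\ge0,
\]
where the infimum is over all nonempty clusters with any finite number of regions. By \eqref{eq:isop} and comparison with a ball of unit volume, $1\le\gamma<10$. Set $\rho=1/160$.

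\begin{lemma}[good regions]\label{lem:good}
If $P(\F)\le20H(\F)$, then at least $H(\F)/2$ regions of $\F$ satisfy
\[
20^{-3}\le|F_i|\le90,\qquad |F_i\cap(F_i+u)|\ge|F_i|/2\quad\text{for all }|u|\le\rho .
\]
\end{lemma}

\begin{proof}
Since $\sum P(F_i)\le40H(\F)$, the regions with $P(F_i)>80h(|F_i|)$ contribute at most half of $H(\F)$. Hence at least $H(\F)/2$ nonempty regions satisfy $4|F_i|^{2/3}\le P(F_i)\le80\min\{1,|F_i|\}$. Now use $|F_i\setminus(F_i+u)|\le|u|P(F_i)$.
\end{proof}

For a set $A$ of finite positive volume put $\sigma_A(u)=|A\setminus(A+u)|/|A|$. This function is even and subadditive. Since $\int|A\cap(A+w)|\,dw=|A|^2$, there is $w$ with $|w|\le|A|^{1/3}$ and $\sigma_A(w)\ge1/2$. Dividing $w$ into equal steps we find
\begin{equation}\label{eq:sigma}
\max_{|u|\le\rho}\sigma_A(u)\ge c|A|^{-1/3}\qquad\text{if }|A|\ge1 .
\end{equation}

We now fill a set with random translates of a cluster, each placed behind the previous ones. This is Matheron's ``dead leaves'' construction, which was used to build foams in \cite{KORW}. The concavity of $h$ yields a gain whenever a region is partly hidden. We write $P(\G;A)$ for the area of the interfaces of $\G$ in the open set $A$.

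\begin{lemma}[filling]\label{lem:fill}
Let $\F$ be a nonempty bounded cluster with $P(\F)\le20H(\F)$, and let $\Omega=\Omega(\F)$. Let $A$ be a nonempty bounded open set of finite perimeter, and put $\sigma=\max\{\sigma_A,\sigma_\Omega\}$. For all $|u|\le\rho$ and $\eps>0$ there is a cluster $\G$ with $\Omega(\G)\subseteq A$ and
\[
P(\G;A)-\gamma H(\G)\le\frac{|A|}{|\Omega|}\bigl(e(\F)-cH(\F)\sigma(u)\bigr)+\eps .
\]
\end{lemma}

\begin{proof}
Let $B$ be a ball containing $A-\Omega$, and let $t_1,t_2,\dots$ be independent uniform points of $B$. The regions of $\G^k$ are the sets
\[
A\cap(F_i+t_j)\setminus\bigcup_{l<j}(\Omega+t_l),\qquad i\ge1,\quad j\le k.
\]
Each translate of $\Omega$ covers a given point of $A$ with probability $\alpha=|\Omega|/|B|$. Hence the expectation of $P(\G^k;A)$ is at most
\[
\sum_{j\ge1}(1-\alpha)^{j-1}\frac{|A|}{|B|}P(\F)=\frac{|A|}{|\Omega|}P(\F).
\]

Almost surely $H(\G^k)$ increases to $\int_A(1+|G_x|)^{-1}dx$, where $G_x$ is the region which eventually contains $x$. Fix $x\in A$, and let $j$ be the first index with $z=x-t_j\in\Omega$. Then $z$ is uniform in $\Omega$, and is independent of $j$ and $t_1,\dots,t_{j-1}$. If $z\in F_i$, then $|G_x|=|F_i|-\ell$, where $\ell$ is the volume of the set of $y\in F_i$ such that $x+y-z$ is outside $A$ or is covered before $x$. Moreover
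\[
\frac1{1+|G_x|}\ge\frac1{1+|F_i|}+\frac{\ell}{(1+|F_i|)^2}.
\]
Let $\pi(x,w)$ be the probability that $x+w$ is outside $A$ or is covered strictly before $x$. It equals $1$ if $x+w\notin A$, and $\sigma_\Omega(w)/(1+\sigma_\Omega(w))$ otherwise. So $\int_A\pi(x,w)\,dx\ge|A|\sigma(w)/2$, and the limit of the expectation of $H(\G^k)$ is at least
\[
\frac{|A|}{|\Omega|}\Bigl(H(\F)+\sum_{i\ge1}\frac1{2(1+|F_i|)^2}\int_{F_i}\int_{F_i}\sigma(y-z)\,dy\,dz\Bigr).
\]
For a region as in Lemma~\ref{lem:good}, integrate $\sigma(u)\le\sigma(y-z)+\sigma(y-u-z)$ over $y\in F_i\cap(F_i+u)$ and $z\in F_i$. This shows that the double integral is at least $|F_i|^2\sigma(u)/4$. The sum is therefore at least $cH(\F)\sigma(u)$. For large $k$, some realization of $\G^k$ satisfies the statement.
\end{proof}

\begin{corollary}\label{cor:surface}
Let $\F$ be bounded, with $P(\F)\le20H(\F)$ and $H(\F)\ge1$. Then
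\[
\sigma_{\Omega(\F)}(u)\le C\,\frac{e(\F)}{H(\F)}\quad\text{for }|u|\le\rho,
\qquad H(\F)\le C\,e(\F)^2 .
\]
\end{corollary}

\begin{proof}
In Lemma~\ref{lem:fill} we have $P(\G;A)-\gamma H(\G)\ge e(\G)-P(A)\ge-P(A)$. Take $A$ to be a ball, divide by $|A|$ and let the radius tend to infinity. This gives the first estimate. The second follows from it and \eqref{eq:sigma}, because $1\le|\Omega(\F)|\le(20H(\F))^{3/2}$.
\end{proof}

\begin{corollary}\label{cor:big}
There is an absolute constant $v_1$ such that every bounded open set $A$ of finite perimeter with $|A|>v_1$ contains a cluster $\G$ with $P(\G;A)-\gamma H(\G)<-\gamma$.
\end{corollary}

\begin{proof}
Let $V=|A|$ be large. Choose a nonempty minimal cluster $\F'$ with $e(\F')\le V^{-2/3}H(\F')$, so that $P(\F')\le11H(\F')$. By \eqref{eq:isop} at most $11V^{-2/3}H(\F')$ of its regions have volume larger than $V$. Give these to the external region. The resulting cluster $\F$ satisfies
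\[
P(\F)\le20H(\F),\qquad e(\F)\le CV^{-2/3}H(\F),\qquad|\Omega(\F)|\le20V^{1/3}H(\F),
\]
where the last estimate follows again from \eqref{eq:isop}. By Lemma~\ref{lem:fill} and \eqref{eq:sigma} there is $\G$ with
\[
P(\G;A)-\gamma H(\G)\le\frac{H(\F)}{|\Omega(\F)|}\bigl(CV^{1/3}-cV^{2/3}\bigr)+1 .
\]
For large $V$ the right hand side is at most $1-cV^{1/3}/40$.
\end{proof}

\begin{definition}[optimal cluster]
Let $T$ be a positive integer. A cluster without empty regions is \emph{$T$-optimal} if it minimizes $e$ among all clusters with $H\ge T$ and any finite number of regions.
\end{definition}

\begin{proposition}\label{prop:optimal}
There is an absolute constant $D\ge1$ such that the following hold.
\begin{enumerate}
\item For every $T$ there are $T$-optimal clusters. Each is minimal and connected, has more than $T$ regions, and satisfies
\[
1/D\le|E_i|\le D,\qquad\operatorname{diam}E_i\le D,\qquad p_i\ge1/D\qquad(i\ge1).
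\]
\item Given $R>0$, if $T$ is large enough then for every $T$-optimal cluster there is a ball of radius $R$ disjoint from $E_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $N\ge2T$. The function $I(\va)-\gamma\sum h(a_i)$ is continuous and coercive on $[0,\infty)^N$. So $e$ attains its minimum among $N$-clusters with $H\ge T$. Let $\E$ be any minimizer. It is a minimal cluster. Comparison with $2T$ balls of unit volume gives $e(\E)\le10T$, hence $P(\E)\le20H(\E)$.

\emph{Step 1: $\E$ is $\Lambda$-minimal for an absolute constant $\Lambda$.}
Suppose that $P(\E')\le P(\E)$ and that $d=d(\E,\E')$ is smaller than a suitable absolute constant. Then $H(\E')\ge H(\E)-d$. By Lemma~\ref{lem:good}, at least $H(\E)/2$ regions of $\E'$ have volume between $20^{-3}/2$ and $91$. So a dilation of factor $1+s$, with $0\le s\le1$, increases $H(\E')$ by at least $csH(\E)$. Take $s=d/(cH(\E))$. The dilated cluster has $H\ge H(\E)$, so its perimeter is at least $P(\E)$. Thus
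\[
P(\E)\le(1+s)^2P(\E')\le P(\E')+60sH(\E)\le P(\E')+Cd .
\]

\emph{Step 2: existence.}
By Proposition~\ref{prop:density} each nonempty region of $\E$ has volume at least $v_\Lambda$. By Corollary~\ref{cor:surface}, $P(\E)\le20H(\E)\le CT^2$. So \eqref{eq:isop} bounds the number of nonempty regions independently of $N$. The minimum is therefore constant for large $N$, and $T$-optimal clusters exist. From now on $\E$ is any of them. Step~1 applies to it, and it has more than $T$ regions because $h<1$.

\emph{Step 3: the regions.}
If one of $E_0,E_1,\dots$ had two chambers, we could give a new label to a bounded one. This would increase $H$ without changing $P$. So $\E$ is connected. If $|E_i|>v_1$ with $i\ge1$, replace $E_i$ by the cluster $\G$ of Corollary~\ref{cor:big}. Since $H(\G)>1>h(|E_i|)$, this increases $H$, and it decreases $e$. Hence $v_\Lambda\le|E_i|\le v_1$, and $\operatorname{diam}E_i\le2v_1/v_\Lambda$.

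Since $\E$ minimizes $P$ at fixed $H$, there is a multiplier $\mu$ with $p_i=\mu h'(|E_i|)$ for all $i\ge1$. We have $2P(\E)=3\mu\sum|E_i|h'(|E_i|)$, and the sum is at most $H(\E)\le P(\E)$. So $\mu\ge2/3$ and $p_i\ge\frac23(1+v_1)^{-2}$.

\emph{Step 4: the ball.}
Comparison with disjoint copies of a cluster whose ratio $P/H$ is close to $\gamma$ shows that $e(\E)/T\to0$ as $T\to\infty$. Let $\Omega=\Omega(\E)$. By Corollary~\ref{cor:surface} and subadditivity,
\[
\frac1{|\Omega|}\int_\Omega|B(x,R+1)\cap E_0|\,dx=\int_{B(0,R+1)}\sigma_\Omega(w)\,dw\le C(R+1)^4\,\frac{e(\E)}T .
\]
For large $T$ there is thus a point $x$ with $|B(x,R+1)\cap E_0|<v_\Lambda$. By Proposition~\ref{prop:density}, $B(x,R)$ does not meet $E_0$.
\end{proof}

\begin{proposition}[nearby volumes]\label{prop:nearby}
Let $R>1$, let $T$ be as in Proposition~\ref{prop:optimal}(2), and let $\vb\in\RR^N_+$ be the volumes of a $T$-optimal cluster. If $\va$ is close enough to $\vb$, then every $\E\in\M(\va)$ is connected and satisfies
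\[
\operatorname{diam}E_i\le D+2,\qquad p_i\ge1/(2D)\qquad(i\ge1).
\]
Moreover some ball of radius $R-1$ is disjoint from $E_0$.
\end{proposition}

\begin{proof}
It suffices to prove this for $\E\in\M^*(\va)$. Indeed positive pressures force $\vm(\E)=\va$, and then $\M^*(\va)=\M(\va)$. So let $\va^k\to\vb$ and $\E^k\in\M^*(\va^k)$. We show that the conclusions hold along a subsequence.

We have $\limsup P(\E^k)\le I(\vb)$. A modification of $\E^k$ on a set of small volume $d$ becomes admissible after a dilation of factor $(1+2d/\min_ia_i^k)^{1/3}$. Hence the $\E^k$ are $\Lambda'$-minimal, with $\Lambda'$ depending on $\vb$ but not on $k$. By \eqref{eq:isop} and Proposition~\ref{prop:density}, their bounded chambers are bounded in number and diameter. The closure of $\Omega(\E^k)$ is connected, so after translations a subsequence converges in $L^1$ to a cluster $\E^\infty$.

This limit has $\vm(\E^\infty)\ge\vb$ and $P(\E^\infty)\le I(\vb)$. By optimality both are equalities. So $\E^\infty$ is $T$-optimal, $P(\E^k)\to P(\E^\infty)$ and $H(\E^k)\to H(\E^\infty)$.

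The bounded chambers of $\E^k$ have volumes in a fixed compact subset of $(0,\infty)$. If $\E^k$ were not connected, a new label would therefore increase $H$ by a fixed amount without changing $P$. For large $k$ this contradicts the optimality of $\E^\infty$. Next, by Proposition~\ref{prop:density}, for large $k$ and all $i\ge0$ every point of $E_i^k$ is within distance $1$ of $E_i^\infty$. This gives the diameter bounds and the ball. Finally, Theorem~\ref{thm:comp}(2) allows us to pass to the limit in \eqref{eq:first}, so the pressures converge to those of $\E^\infty$.
\end{proof}

\section{Clusters with spherical faces}\label{sec:spherical}

Minimality plays no role in this section or the next. Let $\Q$ be the five-dimensional space of polynomials $f(x)=-\frac\kappa2|x|^2+\xi\cdot x+\eta$, with the Lorentz product
\[
\sca f{f'}=\xi\cdot\xi'+\kappa\eta'+\kappa'\eta .
\]
We write $\kappa=\kappa(f)$. At every point $\sca ff=|\nabla f|^2+2\kappa f$. In particular composition with a rigid motion preserves $\kappa$ and the product. If $\sca ff=1$, then $\{f=0\}$ is a sphere with centre $\xi/\kappa$ and radius $1/|\kappa|$, or a plane. The null vectors are the constants and the multiples of $|\cdot-x|^2$, and
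\begin{equation}\label{eq:null}
\sca f1=\kappa(f),\qquad\sca f{-\tfrac12|\cdot-x|^2}=f(x).
\end{equation}
The following description is a local version of the Voronoi representations in \cite{Mou,MN}.

\begin{lemma}[potentials]\label{lem:pot}
The chambers $A$ of a spherical cluster have unique \emph{potentials} $f_A\in\Q$ with the following properties. The potential of the unbounded chamber is $0$. On a face between $A$ and $A'$, the difference $f_A-f_{A'}$ vanishes and its gradient is the unit normal pointing into $A$.

The chambers which meet at a point have potentials with affinely independent gradients there. Near that point, each of them is the set where its potential exceeds those of the others.
\end{lemma}

\begin{proof}
Each oriented face determines an element of $\Q$ which vanishes on it and whose gradient is the unit normal. Around an edge the three normals have sum zero. So the sum of the three polynomials vanishes with its gradient along the edge, and is zero. Since $\RR^3$ is simply connected, we can define $f_A$ by adding the polynomials of the faces crossed by a generic path from the unbounded chamber to $A$. At a point of the film, the gradients of the potentials are the vertices of a regular simplex. Each local sector is the intersection of the inner sides of its faces, which gives the last statement.
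\end{proof}

For a connected spherical cluster we write $f_0=0,f_1,\dots,f_N$ for the potentials, and $\kappa_i=\kappa(f_i)$. They satisfy
\begin{equation}\label{eq:unit}
\sca{f_i-f_j}{f_i-f_j}=1\qquad\text{whenever $E_i$ and $E_j$ are adjacent.}
\end{equation}

\begin{lemma}[families]\label{lem:family}
For each $N$ there is a null set $Z_N\subset\RR_+^N$ with the following property. Every connected spherical $N$-cluster $\E$ with $\vm(\E)\notin Z_N$ belongs to a family $\E(y)$, $y\in U$, of connected spherical clusters such that:
\begin{enumerate}
\item $U$ is a real analytic manifold, the potentials are analytic in $y$, and $\E(y)$ is the image of $\E$ under a diffeomorphism depending smoothly on $y$;
\item $y\mapsto\vm(\E(y))$ is a submersion;
\item if $y\in U$ and $L$ is a linear isometry of $\Q$ close to the identity, then the $Lf_i(y)$ are the potentials of $\E(y')$ for some $y'$ close to $y$.
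\end{enumerate}
\end{lemma}

\begin{proof}
Cover the film by finitely many balls with rational centres and radii, so that the local description of Lemma~\ref{lem:pot}, with independent gradients, holds in the closed balls of double radius. Call \emph{scheme} the list of these balls and of the labels used in each. A cluster is determined by its potentials and a scheme, and there are countably many schemes.

Perturb $(f_1,\dots,f_N)$ slightly in $\Q^N$. In each ball the differences of the potentials remain part of a coordinate system, so there is a vector field which transports them along the perturbation. Glue these fields with a partition of unity. Their flow shows that the same local rule defines a partition of $\RR^3$, which is the image of $\E$ under a diffeomorphism depending smoothly on the potentials. If \eqref{eq:unit} still holds, this partition is a connected spherical cluster.

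Thus each scheme and adjacency graph give a smooth volume map on an open subset of $\Q^N$. The algebraic set defined by \eqref{eq:unit} is a finite union of analytic manifolds. Let $Z_N$ be the set of critical values of all the volume maps restricted to all these manifolds. It is null by Sard's theorem. If $\vm(\E)\notin Z_N$ we obtain a family satisfying (1) and (2). To obtain (3), take the product of its parameter space with a neighbourhood of the identity in the isometry group of $\Q$, and shrink the result. This is possible because isometries preserve \eqref{eq:unit}.
\end{proof}

For the rest of this section fix such a family. By (3), on a dense open subset of $U$ we have $\kappa_i\ne\kappa_j$ for all adjacent regions, so no face is planar. On this subset consider the following finitely many equations:
\begin{itemize}
\item $f_j-f_i=\pm(f_k-f_i)$;
\item the vanishing of a signed sum of the side lengths of a closed polygon, with at most $N$ sides, whose corners are centres of faces.
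\end{itemize}
We call a point $y$ of the subset \emph{generic} if each of these equations which holds at $y$ holds in a neighbourhood of $y$. Generic points form a dense open set.

Fix a generic point and an index $i\ge1$. We define a graph $\Gamma_i$. Its nodes are the distinct spheres $S$ which contain faces of $E_i$, and we place $S$ at its centre $c_S$. Two nodes are joined by a \emph{bar} if they contain faces of $E_i$ which meet along an edge. The corresponding unit polynomials $u,u'$ satisfy $\sca u{u'}=s/2$ with $s=\pm1$. Writing $\kappa=\kappa(u)$ and $\kappa'=\kappa(u')$, the length of the bar is
\begin{equation}\label{eq:length}
\frac{\sqrt{\kappa^2+\kappa'^2-s\kappa\kappa'}}{|\kappa\kappa'|}.
\end{equation}
A triangle of $\Gamma_i$ is \emph{flat} if its three spheres contain a common circle. Any two of these spheres determine the third, so different flat triangles have no common bar.

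\begin{lemma}[zero sums]\label{lem:zero}
If the lengths of the bars of a simple cycle of $\Gamma_i$ have a vanishing signed sum, then the cycle is a flat triangle.
\end{lemma}

\begin{proof}
Let $S_j=\{u_j=0\}$ be the spheres of the cycle, in cyclic order, with $\sca{u_j}{u_j}=1$. By genericity the signed sum still vanishes for the polynomials $Lu_j$, for all $L$ close to the identity. Now $\kappa(Lu_j)=\sca{u_j}{L^{-1}1}$, and $L^{-1}1$ ranges over an open subset of the null cone. By \eqref{eq:null} and \eqref{eq:length} there are signs $\eps_j$ such that
\[
\sum_j\eps_j\sqrt{u_j^2+u_{j+1}^2-s_ju_ju_{j+1}}\prod_{l\ne j,j+1}u_l=0
\]
on an open subset of $\RR^3$. The left hand side is analytic in the complement of the circles $S_j\cap S_{j+1}$, which is connected. So it vanishes identically.

Evaluate it at the points of $S_j$ which lie on no other sphere of the cycle. Only two terms survive, and we find that $u_{j-1}u_{j+1}$ has the same sign at all these points. Hence the circles $S_j\cap S_{j-1}$ and $S_j\cap S_{j+1}$ coincide. All the spheres therefore contain one circle. Their mutual angles are multiples of $60$ degrees, so there are exactly three of them.
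\end{proof}

Let $\Sigma_S$ be the part of $\partial E_i$ contained in $S$, oriented by the outer normal of $E_i$. Write $\partial\Sigma_S=\sum_{S'}\beta_{SS'}$, where $\beta_{SS'}=-\beta_{S'S}$ is a $1$-chain in the circle $S\cap S'$.

At a vertex $v$ of $E_i$ three of its faces meet, with independent normals. They give a triangle $\tau_v$ of $\Gamma_i$ whose nodes are not collinear. We orient it by the cyclic order of the faces around $v$, so that
\[
\partial\beta_{SS'}=\sum_v[\tau_v:SS']\,v,
\]
where $[\tau:SS']$ is the coefficient of the oriented bar $SS'$ in $\partial\tau$. The coefficients of a boundary have sum zero, so $\sum_v\tau_v$ is a $2$-cycle.

We call a real vector $\alpha=(\alpha_v)$ \emph{closed} if $\sum\alpha_v\tau_v$ becomes a $2$-cycle after adding a linear combination of flat triangles. This combination is unique, and it involves only bars of the triangles $\tau_v$ with $\alpha_v\ne0$. The closed vectors form a linear space, which is spanned by its nonzero elements of minimal support. We call these \emph{circuits}.

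An analytic curve $y(t)$ through the generic point $y(0)$ is \emph{isobaric for $E_i$} if $\kappa_j-\kappa_i$ is constant for every region $E_j$ adjacent to $E_i$. For small $t$ the graph $\Gamma_i$ does not change along such a curve, and the radii of the spheres and the lengths of the bars are constant.

The next lemma is a variant of the theorem of Gallet, Grasegger, Legersk\'y and Schicho~\cite{GGLS} that a flexible polyhedron contains a zero-sum cycle. The use of valuations follows Connelly, Sabitov and Walz~\cite{CSW}.

\begin{lemma}[circuits are rigid]\label{lem:rigid}
Let $y(t)$ be isobaric for $E_i$ and let $\alpha$ be a circuit. Then there are rotations $\Phi(t)$ such that
\[
c_S(t)-c_{S'}(t)=\Phi(t)\bigl(c_S(0)-c_{S'}(0)\bigr)
\]
for all bars $SS'$ of the triangles $\tau_v$ with $\alpha_v\ne0$.
\end{lemma}

\begin{proof}
Let $\tau$ be one of these triangles. After a rotation depending analytically on $t$, the vectors of its bars are constant. Suppose that a bar of another one has a nonconstant coordinate. This coordinate is transcendental over $\CC$ in the field of meromorphic germs at $t=0$. So there is a valuation ring $\mathcal O\supset\CC$ of that field which does not contain it. Let $k\supseteq\CC$ be the algebraic closure of the residue field.

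Call a bar \emph{finite} if its vector belongs to $\mathcal O^3$. For an infinite bar, divide the vector by a coordinate of least valuation and take the residue. This gives a nonzero vector of $k^3$, which is isotropic because the bar has constant length. We call its span the \emph{direction} of the bar.

In any triangle, flat or not, the scalar products of the bars are constant. So the direction of an infinite bar is orthogonal to the residues of the finite bars and to the directions of the infinite bars of the same triangle. Orthogonal isotropic lines of $k^3$ coincide. Hence all infinite bars of a triangle have the same direction.

Let $z$ be the $2$-cycle which completes $\alpha$, and let $\delta$ be the direction of one of its infinite bars. Let $z'$ be the part of $z$ made of the triangles with an infinite bar of direction $\delta$. Every triangle of $z$ containing such a bar belongs to $z'$. So $\partial z'$ is a $1$-cycle consisting of finite bars with residues in $\delta^\perp$.

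On the plane $\delta^\perp$ the quadratic form is the square of a linear form $\lambda$. On the residue of a bar of $\partial z'$, the value of $\lambda$ is therefore plus or minus the length of the bar. The vectors around a cycle add up to zero, so every simple cycle in the support of $\partial z'$ has a vanishing signed sum. By Lemma~\ref{lem:zero}, $\partial z'$ is a combination of boundaries of flat triangles. Thus the restriction of $\alpha$ to the triangles of $z'$ is closed. It is nonzero and omits $\tau$, which contradicts the minimality of the support of $\alpha$.
\end{proof}

\begin{proposition}[isobaric variations preserve volume]\label{prop:bellows}
If $y(t)$ is isobaric for $E_i$, then $\frac d{dt}|E_i|=0$ at $t=0$.
\end{proposition}

\begin{proof}
Put $\omega(\beta)=\frac12\int_\beta x\times dx$. By Stokes' theorem, $\omega(\partial\Sigma)=\int_\Sigma\nu$ for any $2$-chain $\Sigma$. Each sphere moves by a translation, so
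\[
\frac d{dt}|E_i|=\sum_S\dot c_S\cdot\int_{\Sigma_S}\nu
=\sum_{\text{bars}}(\dot c_S-\dot c_{S'})\cdot\omega(\beta_{SS'}).
\]

To each flat triangle assign a fixed point of its common circle, and to each $\tau_v$ assign the point $v$. Given a closed vector $\alpha$, write its completion as $\sum z_\tau\tau$, and let $x_\tau$ be the point assigned to $\tau$. For each bar choose a real $1$-chain $\beta^\alpha_{SS'}=-\beta^\alpha_{S'S}$ in $S\cap S'$ with boundary $\sum z_\tau[\tau:SS']\,x_\tau$. This is possible because the coefficients have sum zero. We take the zero chain for bars which do not occur. Define
\[
W(\alpha)=\sum_{\text{bars}}(\dot c_S-\dot c_{S'})\cdot\omega(\beta^\alpha_{SS'}).
\]
The value of $\omega$ on the whole circle $S\cap S'$ is parallel to $c_S-c_{S'}$, hence orthogonal to $\dot c_S-\dot c_{S'}$. So $W$ does not depend on the choice of the chains, and is linear. Also $W(1,\dots,1)=\frac d{dt}|E_i|$. It remains to prove that $W$ vanishes on circuits.

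Let $\alpha$ be a circuit. By Lemma~\ref{lem:rigid} there is $w\in\RR^3$ with $\dot c_S-\dot c_{S'}=w\times(c_S-c_{S'})$ on all bars which occur. The chain $\sum_{S'}\beta^\alpha_{SS'}$ is a cycle in $S$, so it bounds a $2$-chain $\Sigma_S^\alpha$ in $S$. The sum $\sum_S\Sigma^\alpha_S$ has no boundary. Since the field $w\times(x-c_S)$ is tangent to $S$,
\[
W(\alpha)=\sum_S\int_{\Sigma_S^\alpha}(w\times c_S)\cdot\nu=\sum_S\int_{\Sigma^\alpha_S}(w\times x)\cdot\nu=0,
\]
because $w\times x$ has zero divergence.
\end{proof}

\begin{corollary}[independence of the curvatures]\label{cor:indep}
The map $\boldsymbol\kappa=(\kappa_1,\dots,\kappa_N)\colon U\to\RR^N$ is a submersion on a dense open set of generic points.
\end{corollary}

\begin{proof}
The generic points near which $\boldsymbol\kappa$ has constant rank form a dense open set. At such a point each vector of $\ker d\boldsymbol\kappa$ is tangent to an analytic curve which is isobaric for all the regions. By Proposition~\ref{prop:bellows}, $\ker d\boldsymbol\kappa\subseteq\ker d\vm$. Since $d\vm$ has rank $N$, so does $d\boldsymbol\kappa$.
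\end{proof}

\section{Spherical clusters with generic volumes}\label{sec:generic}

We call a family of triangles \emph{linked} if any two of them are joined by a sequence of triangles of the family in which consecutive ones share a side.

\begin{lemma}\label{lem:twenty}
Let $J$ be the set of indices of a finite linked family of triangles, and suppose $|J|>20$. Consider all $(f_s)_{s\in J}$ in $\Q^J$ such that:
\begin{enumerate}
\item $\sca{f_s}{f_s}=1$ for all $s$, and $\sca{f_s}{f_{s'}}=1/2$ for all sides $ss'$;
\item there are $n,w\in\Q$ with $\sca nn\ne0$ such that $\sca{f_s}n=0$ and $\sca{f_s}w=1$ for all $s$.
\end{enumerate}
The corresponding vectors $(\kappa(f_s))_{s\in J}$ form a null subset of $\RR^J$.
\end{lemma}

\begin{proof}
Let $f,f',f''$ be the polynomials of a triangle. The orthogonal complement $\Pi$ of $n,f,f'$ is a nondegenerate plane. The vector $g=f''-(f+f')/3$ lies in $\Pi$ and satisfies $\sca gg=2/3$ and $\sca gw=1/3$. It thus belongs to the intersection of a nondegenerate conic with a line. So $n,w,f,f'$ leave at most two choices for $f''$.

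Since the family is linked, $n$, $w$ and the two polynomials of one side determine all the $f_s$ up to finitely many choices. These are $20$ real parameters. The set in the statement is therefore semialgebraic of dimension at most $20$.
\end{proof}

\begin{theorem}[generic spherical clusters are thin]\label{thm:thin}
Let $\E$ be a connected spherical $N$-cluster with $\vm(\E)\notin Z_N$. Suppose that $E_1,\dots,E_N$ have diameter less than $r$, and that every face of $E_0$ lies in a sphere of radius less than $r$. Then every ball of radius $50r$ meets $E_0$.
\end{theorem}

\begin{proof}
Suppose that $B(x_0,50r)$ does not meet $E_0$. By Corollary~\ref{cor:indep} we may replace $\E$ with a nearby member $\E(y)$ of its family such that $y$ is generic, $\boldsymbol\kappa$ is a submersion at $y$, and $\boldsymbol\kappa(y)$ avoids the finitely many null sets given by Lemma~\ref{lem:twenty} for $J\subseteq\{1,\dots,N\}$. The bounds on the diameters and radii persist, and $B(x_0,45r)$ does not meet $E_0$.

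Call a vertex \emph{inner} if it does not belong to $\partial E_0$. To an inner vertex $v$ associate the oriented simplex $\Delta_v=[i,j,k,l]$ of its four labels, ordered so that the gradients of $f_j-f_i$, $f_k-f_i$, $f_l-f_i$ at $v$ form a positive basis. Let $z=\sum\Delta_v$, the sum being over the inner vertices. We map these simplices affinely to $\RR^3$ by choosing points $x_i\in E_i$, $i\ge1$, which together with $x_0$ are in general position.

\emph{Step 1: $z$ covers $x_0$ with algebraic multiplicity $\pm1$.}
Let $\varphi$ be the continuous function equal to $f_i$ in $E_i$. Let $\chi_i=(\eps+f_i-\varphi)_+$ in a thin neighbourhood of $\overline{E_i}$, and $\chi_i=0$ elsewhere. For small $\eps>0$ this function is continuous, by Lemma~\ref{lem:pot}. The map $\Theta=\sum\chi_ix_i/\sum\chi_i$ moves each point of $\overline{B(x_0,3r)}$ by less than $2r$. So it has degree $1$ at $x_0$.

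By general position, $\Theta$ takes the value $x_0$ only where four of the $\chi_i$ are positive. This happens in a small neighbourhood of each vertex. There the normalized weights give a homeomorphism onto the open simplex. In the coordinates $f_j-f_i$, $f_k-f_i$, $f_l-f_i$ this homeomorphism is the same for all vertices. So, up to a fixed sign, the degree of $\Theta$ is the multiplicity of $z$.

\emph{Step 2: changing the external pressure.}
Since $\boldsymbol\kappa$ is a submersion, there is an analytic curve $y(t)$ with $y(0)=y$ and
\[
\kappa_i(t)=\kappa_i(0)+t\qquad(i=1,\dots,N).
\]
At an inner vertex $v$ with labels $i,j,k,l$, the three spheres given by $f_j-f_i$, $f_k-f_i$, $f_l-f_i$ have constant radii. Their centres form a nondegenerate triangle with constant sides. So there is a unique analytic family of orientation preserving rigid motions $g_v(t)$ such that
\begin{equation}\label{eq:gv}
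(f_s-f_{s'})(t)\circ g_v(t)=(f_s-f_{s'})(0)\qquad\text{for all }s,s'\in\{i,j,k,l\}.
\end{equation}
Group the inner vertices according to the family $g_v$, and write accordingly $z=\sum_gz_g$.

We claim that only labels of regions adjacent to $E_0$ occur in $\partial z_g$. Suppose that $E_i$ is not adjacent to $E_0$. Then all its vertices are inner, and the curve is isobaric for $E_i$. Different neighbours of $E_i$ give different spheres, since otherwise genericity would yield a linear relation among the $\kappa_j$ near $y$. So the nodes of $\Gamma_i$ are the labels of the neighbours. The three polynomials $f_j-f_i$ of a triangle of $\Gamma_i$ then have mutual products $1/2$. They are linearly independent, so there are no flat triangles.

Thus every circuit is a $2$-cycle, and its triangles are linked by minimality. By Lemma~\ref{lem:rigid} they move by the same rigid motion. Writing $(1,\dots,1)$ as a combination of circuits, we see that $\sum_{g_v=g}\tau_v$ is a $2$-cycle for each $g$. Up to sign this chain is the link of $i$ in $z_g$. Hence no triangle of $\partial z_g$ contains $i$, as claimed.

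\emph{Step 3: a rigid shell around $x_0$.}
By Step~1, some $\partial z_g$ has nonzero winding number around $x_0$. Its maximal linked parts are $2$-cycles, and one of them has nonzero winding number. Let $J$ be the set of its labels. Then $x_0$ lies in the convex hull of $X=\{x_s:s\in J\}$. By Step~2 each point of $X$ is within distance $r$ of $E_0$, hence at distance at least $44r$ from $x_0$. Therefore
\begin{equation}\label{eq:wide}
\operatorname{diam}X\ge44r .
\end{equation}
Points chosen in adjacent regions are less than $2r$ apart, so $|J|>20$.

By \eqref{eq:gv}, the polynomial $q(t)=f_s(0)-f_s(t)\circ g(t)$ does not depend on $s\in J$. It satisfies $q(0)=0$ and $\kappa(q(t))=-t$. Write $f_s=f_s(0)$. Since $E_s$ is adjacent to $E_0$, equation \eqref{eq:unit} gives $\sca{f_s-q(t)}{f_s-q(t)}=1$. Differentiating twice at $t=0$, with $n=\dot q(0)$, we get
\[
\sca{f_s}n=0,\qquad\sca{f_s}{\ddot q(0)}=\sca nn\qquad(s\in J).
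\]

If $\sca nn\ne0$, the $f_s$ satisfy the conditions of Lemma~\ref{lem:twenty} with $w=\ddot q(0)/\sca nn$. This contradicts the choice of $y$.

If $\sca nn=0$, then $n=\frac12|\cdot-x_*|^2$ for some point $x_*$, because $\kappa(n)=-1$. By \eqref{eq:null} all the spheres $\{f_s=0\}$, $s\in J$, pass through $x_*$. Each has radius less than $r$ and contains a face of $E_s$. So $X\subset B(x_*,3r)$, which contradicts \eqref{eq:wide}.
\end{proof}

\section{Non-spherical minimizers}\label{sec:main}

\begin{proposition}\label{prop:closed}
The set of $\va\in[0,\infty)^N$ such that $\M(\va)$ contains a spherical cluster is closed.
\end{proposition}

\begin{proof}
Let $\va^k\to\va\ne0$ and let $\E^k\in\M(\va^k)$ be spherical. Then $P(\E^k)\to I(\va)$. Let $\F^j$ be the clusters of Theorem~\ref{thm:comp}(1). Since $I$ is subadditive and continuous, each $\F^j$ is minimal, and so is the union of any two of them placed far apart. The closure of $\Omega$ is connected for a minimal cluster, so only one $\F^j$ is nonempty. Hence, up to translations and a subsequence, $\E^k$ converges in $L^1$ to some $\E\in\M(\va)$. We prove that $\E$ is spherical.

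Let $\varphi_k$ be equal, in each chamber of $\E^k$, to the potential of that chamber. It is continuous with compact support, and its gradient jumps by the unit normal across each face. So the trace-free part of its distributional Hessian is the measure
\[
\mu_k=\bigl(\nu\otimes\nu-\tfrac13\mathrm{Id}\bigr)\,\HH^2|_{K^k}.
\]
Thus $\frac23\Delta^2\varphi_k=\operatorname{div}\operatorname{div}\mu_k$. The fundamental solution of $\Delta^2$ is $-|x|/(8\pi)$, so $\varphi_k=\Psi*\mu_k$, with contraction of the indices, where $\Psi=-\frac3{16\pi}\nabla^2|x|$ is homogeneous of degree $-1$.

By Theorem~\ref{thm:comp}(2), $\mu_k$ converges weakly, with bounded mass, to the corresponding measure $\mu$ of $\E$. So $\varphi_k\to\varphi=\Psi*\mu$ in the sense of distributions, and the trace-free Hessian of $\varphi$ is $\mu$. The function $\varphi$ is continuous, since the film of $\E$ has area $O(s^2)$ in balls of radius $s$. In each chamber its Hessian is a multiple of the identity, so it coincides there with an element of $\Q$. The two polynomials on the sides of a face agree on the face. They are different, because $\mu\ne0$ there. So the face lies in a sphere or a plane.
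\end{proof}

\begin{theorem}\label{thm:main}
There is $N_0$ such that for every $N\ge N_0$ there is a nonempty open set $\mathcal A_N\subset\RR^N_+$ with the following property. If $\va\in\mathcal A_N$, then every $\E\in\M(\va)$ has a face which is contained in no sphere and in no plane.

For infinitely many $N$, the set $\mathcal A_N$ can be chosen so that all these clusters are connected and all volumes lie between two positive absolute constants.
\end{theorem}

\begin{proof}
Let $D$ be the constant of Proposition~\ref{prop:optimal}, and put $r=5D$ and $R=50r+1$. For any large $T$, Proposition~\ref{prop:nearby} gives an integer $M>T$ and a nonempty open set $\mathcal B\subset(1/(2D),2D)^M$ such that the following holds. Every minimal cluster with volumes in $\mathcal B$ is connected, its bounded regions have diameter less than $r$, and some ball of radius $50r$ is disjoint from $E_0$. If it is spherical, a face between $E_i$ and $E_0$ has radius $2/p_i\le4D<r$.

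By Theorem~\ref{thm:thin}, no minimal cluster with volumes in $\mathcal B\setminus Z_M$ is spherical. This set is not empty, because $Z_M$ is null. Choose a point $\va$ in it. For every $N\ge M$, Proposition~\ref{prop:closed} gives a relatively open neighbourhood of $(\va,0,\dots,0)$ in $[0,\infty)^N$ on which no minimizer is spherical. Its intersection with $\RR^N_+$ is the required set $\mathcal A_N$. For the second statement take $N=M$, choose the neighbourhood inside $\mathcal B$, and let $T\to\infty$.
\end{proof}

The value of $N_0$ depends on the compactness argument in Proposition~\ref{prop:density}, and we have no numerical bound for it. By the results quoted in the Introduction, $N_0\ge5$. Since Theorem~\ref{thm:thin} discards a null set of volumes, our argument also leaves open the following natural statement.

\begin{conjecture}
For all sufficiently large $N$, no minimal cluster of $N$ equal volumes in $\RR^3$ is spherical.
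\end{conjecture}

\end{document}
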